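\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\dd{\mathbb{D}}
\def\DD{\mathcal{D}}
\def\Ar{\mathrm{Ar}}
\def\d{\mathrm{d}}
\def\eps{\epsilon}

\numberwithin{equation}{section}

\begin{document}

\title{Faltings delta-invariant and the Selberg constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We determine the order of magnitude of the Faltings delta-invariant and of the Zhang-Kawazumi invariant on all moduli spaces of curves at once. After an explicit multiple of the genus is subtracted, both invariants are comparable to the Selberg constant plus the sum of the reciprocal lengths of the short geodesics. The constants are absolute, and the error is logarithmic in the genus. As a consequence we characterize the sequences of Riemann surfaces that asymptotically minimize either invariant.
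\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $X$ be a compact and connected Riemann surface of genus $h \geq 2$. Its delta-invariant $\delta_F(X)$, defined by G.~Faltings in \cite{fa}, is the term in the arithmetic Noether formula that corresponds to the number of nodes in a fiber at a finite place. One therefore expects $\delta_F(X)$ to measure how degenerate $X$ is.

In fixed genus this expectation has been confirmed by J.~Jorgenson \cite{jo}, R.~Wentworth \cite{we}, R.~de Jong \cite{dj} and Faltings \cite{fadeg}. In particular, \cite[Theorem~1.1]{dj} shows that along any semistable degeneration over the disc $\delta_F$ grows like $-(\delta+\varepsilon)\log|t|$, where $\delta$ and $\varepsilon$ are invariants of the dual graph of the special fiber. These results do not say what $\delta_F$ measures on an individual surface, or which surfaces are the least degenerate.

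The same questions arise for the invariant $\varphi(X)$ of N.~Kawazumi \cite{ka} and S.~Zhang \cite{zh}. Put
\[ \delta_\infty = 2-2\log(2\pi^4) \, . \]
R.~Wilms has shown in \cite{wi} and \cite{wi2} that
\begin{equation} \label{wilms} \delta_F(X)-\delta_\infty h \, \geq \, 2(\varphi(X)-h) \, \geq \, -5 \log h \, . \end{equation}
The purpose of this paper is to determine the size of the two excesses in (\ref{wilms}), for every $X$.

Give $X$ its hyperbolic metric and let $Z(s)$ be its Selberg zeta function. We put
\[ c_X = \lim_{s \to 1} \left( \frac{Z'(s)}{Z(s)}-\frac{1}{s-1} \right) \, , \quad \Lambda(X) = \sum_{\ell(\gamma) \leq 1} \frac{1}{\ell(\gamma)} \, , \quad \Xi(X) = c_X+\Lambda(X) \, , \]
where the sum is over unoriented primitive closed geodesics. The number $c_X$ is the Selberg constant of $X$. It is a regularized count of the closed geodesics, in which a long geodesic of length $\ell$ has weight about $\ell e^{-\ell}$. Our main result is as follows.

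\begin{thm} \label{main} There are absolute constants $c_1,c_2,c_3>0$ such that for all compact and connected Riemann surfaces $X$ of genus $h \geq 2$ the inequalities
\[ c_1\, \Xi(X)-c_3\log h \, \leq \, 2(\varphi(X)-h) \, \leq \, \delta_F(X)-\delta_\infty h \, \leq \, c_2\, \Xi(X)+c_3\log h \]
hold.
\end{thm}

No assumption is made on the systole or on the spectral gap. Since the error term is much smaller than $h$, we can identify the extremal surfaces.

\begin{thm} \label{rigidity} Let $X$ run through a sequence of compact and connected Riemann surfaces whose genus $h$ tends to infinity. The following assertions are equivalent. \\
(a) $\delta_F(X)/h \to \delta_\infty$. \\
(b) $\varphi(X)/h \to 1$. \\
(c) $\Xi(X)/h \to 0$. \\
(d) For each $L>0$, the primitive closed geodesics $\gamma$ and the Laplace eigenvalues $\lambda_j$ of $X$ satisfy
\[ \sum_{\ell(\gamma) \leq L} \frac{1}{\ell(\gamma)} + \sum_{0<\lambda_j \leq 1/8} \frac{1}{\lambda_j} = o(h) \, . \]
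\end{thm}

Condition (d) implies that the sequence converges to the hyperbolic plane in the sense of Benjamini and Schramm. By \cite{mi} and \cite{mp} there are sequences satisfying (d) with one member in each genus. Thus the sequences in Theorem~\ref{rigidity} are exactly the asymptotic minimizers of $\delta_F$, and also of $\varphi$.

For arithmetic surfaces Theorem~\ref{main} gives a very small error term.

\begin{thm} \label{congruence} Let $O$ be a maximal order in an indefinite quaternion division algebra over $\qq$. For $q \geq 3$ let $X(q)$ be the quotient of the hyperbolic plane by the group of elements of norm one in $1+qO$, and let $h$ be its genus. Then for each $\eps>0$ we have
\[ \delta_F(X(q)) = \delta_\infty h + O_{O,\eps}(h^\eps) \, , \qquad \varphi(X(q)) = h+O_{O,\eps}(h^\eps) \, . \]
\end{thm}

In the other direction, the lower bound in Theorem~\ref{main} shows that the closed geodesics at the archimedean places contribute to the height of a curve.

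\begin{cor} \label{arithmetic} There are absolute constants $c_4,c_5>0$ with the following property. Let $X$ be a smooth projective geometrically connected curve of genus $h \geq 2$ over a number field $k$ of degree $n$, and let $\omega_a^2$ be the self-intersection of its admissible dualizing sheaf. Then
\[ \frac{\omega_a^2}{n} \geq \frac{h}{2} + \frac{c_4}{n} \sum_{\sigma \colon k \to \mathbb{C}} \Xi(X_\sigma) - c_5 \log h \, . \]
\end{cor}

We make some remarks about earlier work. Jorgenson and J.~Kramer \cite{jk} \cite{jk2} expressed $\delta_F$ in terms of hyperbolic geometry, and derived bounds that involve the systole and the spectral gap. Our upper bound starts from their identity. J.~Yu, X.~Yuan and S.~Zhou \cite[Theorem~1.13]{yyz} proved
\begin{equation} \label{yyz} 10^{-7}h^{-5/3} \leq \frac{\varphi(X)}{\max\{1,1/\mathrm{sys}(X)\}} \leq 10^6h^5 \, . \end{equation}
We use the first of these inequalities to dispose of bounded genus.

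Jorgenson, Kramer, L.~Smajlovi\'c and P.~Spilioti \cite{jkss} (see also the companion paper \cite{comp}) showed that $\varphi/h \to 1$ and that $\delta_F/h$ converges for Benjamini-Schramm convergent sequences with a uniform spectral gap and systole. Up to the value of the limit of $\delta_F/h$, this is a case of the implications from (d) to (a) and (b) above. For congruence towers they obtain $\varphi=h+O(h^{1-1/13})$. The limit of $\delta_F/h$ printed in \cite{jkss} differs from $\delta_\infty$. Our value rests on Wentworth's evaluation \cite{we2} of the bosonization constant, and we include the computation in Section~\ref{sec:upper}.

The main new point is the first inequality in Theorem~\ref{main}. It can be viewed as an archimedean counterpart of Z.~Cinkir's theorem \cite{ci} that the $\varphi$-invariant of a polarized metrized graph dominates its volume. In the archimedean case there is also a main term $h$, which has to be removed exactly. Our results concern orders of magnitude only: we do not determine the best constants $c_1,c_2$, and we do not claim that the error term is optimal.

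We briefly describe the proof. The invariant $\varphi$ is essentially the integral of the Green's function against the square of the Bergman kernel. We write the Green's function as an integral of the heat kernel, truncate at a time $T$, and unfold to the disc. The constant Taylor coefficient of the Bergman kernel gives the main term $h$. The other coefficients cannot all be small, because the Bergman kernel is automorphic, and so every point of the orbit of the base point contributes. This recovers $\Xi(X)$, but with a loss proportional to $T$, and we need $T \geq 1/\lambda_1$. A second argument, using Toeplitz operators on the space of holomorphic differentials, shows that the excess of $\varphi$ also dominates $1/\lambda_1$.

The paper is organized as follows. Sections~\ref{sec:collars} and~\ref{sec:bergman} are preliminary and mostly contain known material. In Section~\ref{sec:robin} we estimate the regularized Green's function on the diagonal, and in Section~\ref{sec:upper} we derive the upper bound. The unfolding argument is carried out in Section~\ref{sec:key}, and the first eigenvalue is treated in Section~\ref{sec:aux}. In Sections~\ref{sec:proofmain} and~\ref{sec:corollaries} we prove the results stated above.

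Throughout, $a \ll b$ means that $a \leq Cb$ for an absolute constant $C>0$, and $a \asymp b$ means $a \ll b \ll a$. Any further dependence is shown by a subscript.

\section{Collars and heat kernels} \label{sec:collars}

Write $X=\Gamma \backslash \dd$, with $\dd$ the Poincar\'e disc of curvature $-1$. Integrals are taken with respect to hyperbolic area, and over $X$ if no domain is indicated. The area of $X$ is $V=4\pi(h-1)$. Let $\Delta$ be the non-negative Laplacian, with eigenvalues $0=\lambda_0<\lambda_1 \leq \cdots$ and real orthonormal eigenfunctions $f_j$. We write $\DD(v)=\int |\d v|^2$.

Our reference for collars is \cite[Chapter~4]{bu}. A primitive closed geodesic $\gamma$ of length $\ell \leq 1$ is called short. It has an open collar $C_\gamma$ with metric
\[ \d r^2+\ell^2\cosh^2 r\, \d\theta^2 \, , \qquad \theta \in \rr/\zz \, , \quad |r|<r_0 \, , \quad \sinh r_0 = 1/\sinh(\ell/2) \, . \]
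These collars are disjoint, and we have $r_0>1.4$ and $2 \leq \ell\cosh r_0 \leq 2.2$. We define two weights on $X$ by
\[ w=\frac{1}{\ell\cosh r} \, , \qquad \rho = 1+\ell w^2 \qquad \textrm{on } C_\gamma \, , \]
and $w=\rho=1$ outside the collars. Then $w \asymp 1+1/\inj$, where $\inj$ is the injectivity radius. In the coordinate $s=\int_0^r w\,\d r$ the metric of $C_\gamma$ is $w^{-2}(\d s^2+\d\theta^2)$, and $|s|<s_0$ with $s_0 \asymp 1/\ell$.

Let $A \geq 1$. A point with $w>A\rho$ lies in a collar, and there $w>A$ and $\cosh r>A$. Direct integration gives
\begin{equation} \label{rhomass} \int_{C_\gamma} \rho \asymp 1 \, , \qquad \int_{C_\gamma \cap \{w>A\rho\}} \rho \ll \frac{1}{A} \, , \qquad \int_{C_\gamma} w^2 \ll \frac{1}{\ell} \, . \end{equation}
Along a line $\theta=\mathrm{const}$, the values of a function $v$ differ from those near an end of the collar by at most $(2s_0\int |\partial_s v|^2\d s)^{1/2}$. Hence
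\begin{equation} \label{poincare} \int_{C_\gamma} \ell w^2v^2 \ll \int_{C_\gamma} v^2 + \frac{1}{\ell}\int_{C_\gamma} |\d v|^2 \, . \end{equation}

We use the same letter for a point $x$ of $X$ and for a lift to $\dd$. A disc of radius $2$ in $\dd$ contains $\ll w(x)$ points of the orbit $\Gamma x$. Suppose that $d(x,gx)<1$ for some $g \neq 1$ in $\Gamma$. Then $x$ lies in a collar, and all such $g$ are powers of its generator $g_0$. We have
\[ \sinh(d(x,g_0^kx)/2)=\sinh(|k|\ell/2)\cosh r \, , \]
so that $d(x,g_0^kx) \asymp |k|/w(x)$ as long as this distance is bounded. Writing $d_g=d(x,gx)$ we find in this case
\begin{equation} \label{near} \sum_{0<d_g<1} \log\frac{e}{d_g} \ll w(x) \ll \#\{g : 1 \leq d_g \leq 3\} \, , \qquad \sum_{0<d_g<1} d_g^{-2} \ll w(x)^2 \, . \end{equation}

Let $p_t(r)$ be the heat kernel of $\dd$ at distance $r$. It is decreasing in $r$, and by \cite{dm} we have
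\begin{equation} \label{heat} p_t(r) \asymp t^{-1}(1+r)(1+r+t)^{-1/2}\, e^{-t/4-r/2-r^2/4t} \, . \end{equation}
We put $\kappa_T(r)=\int_0^T p_t(r)\,\d t$. Then $\kappa_\infty(r)=-\frac{1}{2\pi}\log\tanh(r/2)$. For $r \geq 1$ we have $p_{t+1}(r+\frac12) \gg p_t(r)$. To see this, restrict the convolution $p_{t+1}=p_t*p_1$ to the disc of radius $\frac12$ centered at distance $r-\frac12$ on the relevant ray. Integrating over $t$ gives
\begin{equation} \label{harnack} \kappa_{T+1}(r+\tfrac12) \gg \kappa_T(r) \qquad (r \geq 1) \, . \end{equation}

Let $P_t(x,y)=\sum_{g \in \Gamma} p_t(d(x,gy))$ be the heat kernel of $X$. For $T \geq 1$ we define non-negative functions
\[ U_T(x)=\sum_{g \neq 1} \kappa_T(d(x,gx)) \, , \qquad H_T(x)=\sum_{j \geq 1} \frac{e^{-T\lambda_j}}{\lambda_j}f_j(x)^2 = \int_T^\infty \left(P_t(x,x)-\frac1V\right)\d t \, . \]
There are $\ll w(x)e^r$ orbit points within distance $r$ of $x$. With (\ref{near}) and (\ref{heat}) this gives
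\begin{equation} \label{crude} P_1(x,x) \ll w(x) \, , \qquad U_T(x) \ll_T w(x)e^{-\inj(x)} \, . \end{equation}

\section{Bergman density and Zhang-Kawazumi invariant} \label{sec:bergman}

For a $(1,0)$-form $\omega$ we define the pointwise norm by requiring that $\frac{i}{2}\omega \wedge \bar{\omega}$ be $|\omega|^2$ times the area form. Let $\omega_1,\ldots,\omega_h$ be an orthonormal basis of the space of holomorphic differentials. Its Bergman density is
\[ B(x)=\sum_i |\omega_i(x)|^2 = \max_{\|\omega\|=1} |\omega(x)|^2 \, . \]
The Arakelov measure has density $B/h$. We write
\[ b=\frac{h}{V} \geq \frac{1}{4\pi} \, , \qquad Q=\int (B-b)^2 \, , \]
so that $b$ is the mean value of $B$ and $\int B^2=hb+Q$.

Let $D(z,a) \subset \dd$ denote the disc with center $z$ and radius $a \leq 1$. A holomorphic differential on $\dd$ satisfies
\begin{equation} \label{meanvalue} |\omega(z)|^2 \ll_a \int_{D(z,a)} |\omega|^2 \, . \end{equation}
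In particular $B \ll w$. For a short geodesic $\gamma$ of length $\ell$ we put $m_\gamma=\ell^{-1}\sum_i |\int_\gamma \omega_i|^2$.

\begin{lem} \label{collarB} We have $m_\gamma \ll 1$, and $B \ll 1+m_\gamma\ell w^2$ on $C_\gamma$. In particular $B \ll \rho$ on $X$. Moreover
\[ \frac{m_\gamma^2}{\ell} \ll 1+\int_{C_\gamma}(B-b)^2 \, . \]
\end{lem}
\begin{proof} Let $\|\omega\|=1$, and write $\omega=\sum_n a_ne^{2\pi in\xi}\d\xi$ on $C_\gamma$, with $\xi=\theta+is$. Then $a_0=\pm\int_\gamma\omega$, and
\[ \sum_n |a_n|^2\int_{-s_0}^{s_0}e^{-4\pi ns}\,\d s \leq 1 \, . \]
Hence $|a_0|^2 \ll \ell$. The maximum of $|a_0|^2$ over $\omega$ is $m_\gamma\ell$, so $m_\gamma \ll 1$.

If $w$ is large then $s_0-|s| \gg w$, and the terms with $n \neq 0$ contribute $\ll we^{-2\pi(s_0-|s|)} \ll 1$ to $|\omega|$. The term with $n=0$ contributes $|a_0|w$. If $w$ is bounded we use $B \ll w$. This proves the upper bound for $B$.

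By Parseval's identity the mean of $B$ over a circle $r=\mathrm{const}$ is at least $m_\gamma\ell w^2$. Hence $\int_{|r| \leq 1}B^2 \gg m_\gamma^2/\ell$, which gives the last claim.
\end{proof}

For a real function $v$ on $X$ let $M(v)$ be the hermitian Toeplitz matrix with entries $\frac{i}{2}\int_X v\,\omega_k \wedge \bar{\omega}_l$, and let $M^0(v)$ be its trace-free part. We use the Hilbert-Schmidt norm, so that
\[ \|M(v)\|^2=\|M^0(v)\|^2+\frac1h\left(\int vB\right)^2 \, . \]
Note that $M^0(1)=0$. We take the Zhang-Kawazumi invariant in the matrix form given in \cite[Section~3]{wi2}. On measures of total mass zero the Arakelov-Green's function $g_\Ar$ acts as $-2\pi\Delta^{-1}$, so that this form reads
\begin{equation} \label{phi} \varphi(X)=4\pi\sum_{j \geq 1}\frac{\|M^0(f_j)\|^2}{\lambda_j} \, . \end{equation}

\begin{lem} \label{hankel} For each smooth real function $v$ on $X$ we have
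\[ 0 \leq \int v^2B-\|M(v)\|^2 \leq \int (B+H_1)|\d v|^2 \, . \]
\end{lem}
\begin{proof} By Hodge theory $v\omega_k$ is the orthogonal sum of a holomorphic differential and a form $\partial u_k$. The middle term in the lemma equals $\sum_k\|\partial u_k\|^2$. Write $\bar{\partial}v \wedge \omega_k$ as $a_k$ times the area form. Then $|a_k|=|\d v||\omega_k|$, and $\|\partial u_k\|^2=\pair{a_k,\Delta^{-1}a_k}$.

As $(1-e^{-\lambda})/\lambda \leq 1$, every function $a$ with mean zero satisfies
\begin{equation} \label{split} \pair{a,\Delta^{-1}a} \leq \int|a|^2+\sum_{j \geq 1}\frac{e^{-\lambda_j}}{\lambda_j}|\pair{a,f_j}|^2 \, . \end{equation}
We have $\sum_k|a_k|^2=B|\d v|^2$. Bessel's inequality for the $\omega_k$ gives $\sum_k|\pair{a_k,f_j}|^2 \leq \int f_j^2|\d v|^2$. The lemma follows upon summing (\ref{split}) over $k$.
\end{proof}

\section{The regularized Green's function} \label{sec:robin}

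Following \cite{jk} we put
\[ F(x)=\int_0^\infty\left(P_t(x,x)-p_t(0)-\frac1V\right)\d t \, . \]
This is the value on the diagonal of the hyperbolic Green's function of $X$, after subtraction of the Green's function of $\dd$. We recall from \cite[Section~3]{jk} and \cite[Section~2]{comp} the identities
\begin{equation} \label{jk} \int F=c_X-1 \, , \qquad \Delta F=2(B-b) \, . \end{equation}
From now on we write
\[ T_0=4\log h \, , \qquad W=U_{T_0}+H_{T_0} \, , \qquad S=1+\int W+\Lambda(X) \, . \]
By (\ref{heat}) we have $\int_{T_0}^\infty p_t(0)\,\d t \ll 1/h$. The function $W$ is non-negative, and $W-F$ is the constant $T_0/V+\int_{T_0}^\infty p_t(0)\,\d t$. Hence
\begin{equation} \label{SXi} S=\Xi(X)+4\log h+O(1) \, , \qquad \Delta W=2(B-b) \, . \end{equation}
It is clear from the definitions that
\begin{equation} \label{H1} H_1 \leq W+\int_1^\infty p_t(0)\,\d t \ll W+1 \, . \end{equation}
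Every point of a collar lies on a non-contractible loop of length at most $2.2$. It follows that $\int_{C_\gamma}W \gg 1$.

\begin{prop} \label{Wbounds} (a) For each short geodesic $\gamma$ of length $\ell$ we have
\[ \sup_{C_\gamma}W \leq \sup_{\partial C_\gamma}W+O\left(\log\frac{e}{\ell}+\frac{m_\gamma}{\ell}\right) \, . \]
(b) For each $A \geq 1$ we have
\[ \sup_X W \ll S \, , \qquad \int\rho W \ll S \, , \qquad \int_{\{w>A\rho\}}\rho W \ll \frac{S}{A} \, , \qquad \DD(W) \ll S \, . \]
\end{prop}
\begin{proof} On $C_\gamma$ we have $\Delta W \leq 2B \ll 1+m_\gamma\ell w^2$. The functions $\log(\cosh r_0/\cosh r)$ and $s_0^2-s^2$ vanish on $\partial C_\gamma$, and their Laplacians are $1$ and $2w^2$. Part (a) now follows from the maximum principle.

Let $x$ be a point outside the collars. Within distance $1$ of $x$ we have $w \ll 1$ and $|\Delta W| \ll 1$. By the mean value inequality $W(x)$ is therefore $\ll 1$ plus the integral of $W$ over that neighborhood. The unit neighborhoods of the sets $\partial C_\gamma$ have bounded overlap. Together with (a) this gives $\sup_X W \ll S$ and $\sum_\gamma\sup_{C_\gamma}W \ll S$. The second and third bounds in (b) then follow from (\ref{rhomass}). Finally
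\[ \DD(W)=2\int(B-b)W \leq 2\int BW \ll \int\rho W \ll S \, . \qedhere \]
\end{proof}

The next estimate is a version, for Riemann surfaces, of the relation between the length of an edge of a metrized graph, its Foster coefficient, and the effective resistance between its endpoints.

\begin{prop} \label{foster} We have $\Lambda(X) \ll \int W+Q$.
\end{prop}
\begin{proof} Let $\gamma$ be short. Choose a smooth function $\chi(r)$ with values in $[0,1]$ and compact support in $|r|<r_0$, such that $\chi=1$ for $|r| \leq r_0-1$ and $|\chi'| \leq 2$. The form $\alpha=\chi\,\d s$, extended by zero to $X$, is closed, and $\|\alpha\|^2 \asymp 1/\ell$. It is the orthogonal sum of an exact form and a harmonic form.

The function $a=\d^*\alpha=-w\chi'$ is bounded and supported in $C_\gamma$. By (\ref{split}), the Cauchy-Schwarz inequality and (\ref{H1}), the exact part has square norm
\[ \pair{a,\Delta^{-1}a} \ll 1+\int_{C_\gamma}H_1 \ll \int_{C_\gamma}W \, . \]
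The real and imaginary parts of the $\omega_k$ are an orthonormal basis of the harmonic forms. Their inner products with $\alpha$ are $\ll |\int_\gamma\omega_k|/\ell$. So the harmonic part has square norm $\ll m_\gamma/\ell$. We conclude that
\[ \frac{1}{\ell} \ll \int_{C_\gamma}W+\frac{m_\gamma}{\ell} \, . \]
If $m_\gamma$ is below a suitable absolute constant, the last term can be absorbed on the left. Otherwise it is $\ll m_\gamma^2/\ell$. We apply Lemma~\ref{collarB} and sum over $\gamma$.
\end{proof}

\section{Upper bound for the delta-invariant} \label{sec:upper}

The following identity is due to Jorgenson and Kramer \cite{jk}. We repeat the computation, since we need the exact value of the term linear in $h$.

\begin{prop} \label{deltaformula} We have
\[ \delta_F(X)=(h-1)\delta_\infty-8\log 2\pi-6\log\frac{Z'(1)}{V}+2\int F+2\pi\left(1-\frac1h\right)\DD(F) \, . \]
\end{prop}
\begin{proof} By \cite{we2} we have
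\[ \delta_F(X)=(1-h)a_0+ha_1-6\log\frac{\det{}'\Delta_\Ar}{\mathrm{Area}_\Ar} \, , \]
where $a_0=1-24\zeta'(-1)-6\log 2\pi-2\log 2$ and $a_1=-8\log 2\pi$. By \cite{dp} and \cite{sa} we have
\[ \log\det{}'\Delta=\log Z'(1)+(h-1)\left(4\zeta'(-1)-\tfrac12+\log 2\pi\right) \, . \]
The Arakelov metric is $e^{2\sigma}$ times the hyperbolic metric, where
\[ \sigma(x)=\lim_{y \to x}\left(g_\Ar(x,y)-\log d(x,y)\right) \, . \]
Let $G$ be the kernel of $\Delta^{-1}$, let $\bar{F}$ be the mean of $F$, and put $\psi=(F-\bar{F})/2h$. By (\ref{jk}) we have $\Delta\psi=B/h-1/V$, and hence
\[ g_\Ar(x,y)=-2\pi\left(G(x,y)-\psi(x)-\psi(y)+\DD(\psi)\right) \, . \]
This gives
\[ \sigma=-\log 2-2\pi\bar{F}-2\pi\left(1-\frac1h\right)(F-\bar{F})-\frac{\pi}{2h^2}\DD(F) \, . \]
By Polyakov's formula \cite{ops}, passing from the hyperbolic to the Arakelov metric adds
\[ \frac{1}{2\pi}\DD(\sigma)-\frac{1}{\pi}\int\sigma=4(h-1)\log 2+2\int F+2\pi\left(1-\frac1h\right)\DD(F) \]
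to $-6\log(\det{}'/\mathrm{Area})$. The total coefficient of $h-1$ is
\[ a_1-a_0-24\zeta'(-1)+3-6\log 2\pi+4\log 2=2-2\log 2-8\log\pi=\delta_\infty \, . \qedhere \]
\end{proof}

\begin{prop} \label{upper} We have $\delta_F(X)-\delta_\infty h \ll S+\log h$.
\end{prop}
\begin{proof} We have $\int F \leq S$, and $\DD(F)=\DD(W) \ll S$ by Proposition~\ref{Wbounds}. So it suffices to show that $-\log Z'(1) \ll S$.

Put $\Theta(t)=\int(P_t(x,x)-p_t(0))$. For $s>1$ the trace formula gives $-\log Z(s)=\int_0^\infty\Theta(t)e^{-s(s-1)t}\,\d t/t$. Letting $s \to 1$ we find
\[ -\log Z'(1)=\int_0^\infty\left(\Theta(t)-1+e^{-t}\right)\frac{\d t}{t} \leq \int_0^1\Theta(t)\frac{\d t}{t}+\int U_{T_0}+\int H_{T_0}+1 \, . \]
By (\ref{heat}) the integral $\int_0^1p_t(r)\,\d t/t$ is $\ll r^{-2}$ for $r<1$, and $\ll \kappa_2(r)$ for $r \geq 1$. Hence (\ref{near}) and (\ref{rhomass}) show that the first term on the right is $\ll \Lambda(X)+\int U_{T_0}$.
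\end{proof}

\section{Key inequalities} \label{sec:key}

In this section and the next we assume that $h$ exceeds a sufficiently large absolute constant. We put
\[ E=\max\{\varphi(X)-h,0\}+\log h+\frac{S}{h} \, . \]
Our aim is to prove that $S \ll E$.

Let $K(y,x)=\sum_i\omega_i(y) \otimes \overline{\omega_i(x)}$ be the Bergman kernel. Fix $x \in X$, and choose the uniformization so that $x$ lifts to $0 \in \dd$. After choosing a unit frame at $x$, we may view $K(\cdot,x)$ as a $\Gamma$-invariant holomorphic differential on $\dd$. We write
\[ K(z,x)=a\,\d z+\eta_x(z) \, , \qquad \eta_x(0)=0 \, , \]
with $a$ a constant. As $|K(0,x)|=B(x)$, the pointwise norm of $a\,\d z$ is $B(x)(1-|z|^2)$. We define
\[ R_T(x)=\int_\dd\kappa_T(d(0,z))\,|\eta_x(z)|^2 \, , \qquad N_T=\sum_{j \geq 1}\frac{e^{-T\lambda_j}}{\lambda_j}\|M^0(f_j)\|^2 \, . \]

\begin{prop} \label{unfold} For each $T \geq T_0$ we have
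\[ Q+N_T+\int R_T \ll E+(T-T_0) \, . \]
\end{prop}
\begin{proof} Put $k(\lambda)=\int_0^Te^{-t\lambda}\,\d t$. By (\ref{phi}) and $M^0(f_0)=0$ we have
\begin{equation} \label{threeterms} \frac{\varphi(X)}{4\pi}=N_T+\sum_{j \geq 0}k(\lambda_j)\|M(f_j)\|^2-\frac1h\sum_{j \geq 0}k(\lambda_j)\pair{B,f_j}^2 \, . \end{equation}
The first sum equals
\[ \int_X\int_X\left(\int_0^TP_t(x,y)\,\d t\right)|K(y,x)|^2 \, . \]
We unfold the integral over $y$ to $\dd$. The forms $a\,\d z$ and $\eta_x$ are orthogonal for every radial weight. So the first sum equals
\[ \beta_T\int B^2+\int R_T \, , \qquad \beta_T=\int_\dd\kappa_T(d(0,z))(1-|z|^2)^2 \, . \]
With respect to Lebesgue measure we have $\beta_\infty=\frac{2}{\pi}\int_{|z|<1}\log(1/|z|)=1$. Also
\[ 0 \leq \beta_\infty-\beta_T \leq 4\pi\int_{T_0}^\infty p_t(0)\,\d t \ll 1/h \, . \]
Since $\int B^2 \geq h/4\pi+Q$, the first sum is at least $h/4\pi+Q/2+\int R_T-O(1)$.

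For $j \geq 1$ we have $\pair{B,f_j}=\frac12\lambda_j\pair{W,f_j}$ and $k(\lambda_j) \leq 1/\lambda_j$. Hence the term subtracted in (\ref{threeterms}) is at most $bT+\DD(W)/4h$. By Proposition~\ref{Wbounds} this is $\ll T+S/h$. The proposition follows.
\end{proof}

\begin{prop} \label{orbit} For all $T \geq 1$ and $x \in X$ we have
\[ B(x)^2\,U_T(x) \ll w(x)\,R_{T+1}(x) \, . \]
\end{prop}
\begin{proof} Let $z=g0$ be an orbit point with $d_g=d(0,z) \geq 1$. By invariance we have $|K(z,x)|=B(x)$. Hence
\[ |\eta_x(z)| \geq B(x)-B(x)(1-|z|^2) \geq B(x)\tanh^2(\tfrac12) \, . \]
By (\ref{meanvalue}) and (\ref{harnack}), the disc $D(z,\frac12)$ contributes $\gg B(x)^2\kappa_T(d_g)$ to $R_{T+1}(x)$. A point of $\dd$ lies in $\ll w(x)$ of these discs. Therefore
\[ B(x)^2\sum_{d_g \geq 1}\kappa_T(d_g) \ll w(x)R_{T+1}(x) \, . \]
We have $\kappa_T(3) \gg 1$, and $\kappa_T(r) \ll \log(e/r)$ for $r<1$. So by (\ref{near}) the terms of $U_T(x)$ with $d_g<1$ are dominated by those with $d_g \geq 1$.
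\end{proof}

\begin{cor} \label{withgap} We have $S \ll E+1/\lambda_1$.
\end{cor}
\begin{proof} Take $T=T_0+1/\lambda_1$. Then $H_T \leq \frac12H_{T_0}$, and hence
\[ \tfrac12H_{T_0}(x) \leq \int_{T_0}^TP_t(x,x)\,\d t \leq U_T(x)-U_{T_0}(x)+O(1/h) \, . \]
Thus $W \leq 2U_T+O(1/h)$. Proposition~\ref{unfold} at time $T_0$ gives $Q \ll E$. Proposition~\ref{orbit}, and Proposition~\ref{unfold} at time $T+1$, then give
\[ \int\frac{B^2W}{w} \ll \int R_{T+1}+\frac1h\int B^2 \ll E+\frac{1}{\lambda_1} \, . \]
We still have to remove the weight $B^2/w$. As $\int(B-b)W=\frac12\DD(W) \geq 0$, we have $b\int W \leq \int BW$. We split the last integral according to whether $w>A\rho$ or not. Lemma~\ref{collarB}, Proposition~\ref{Wbounds} and the Cauchy-Schwarz inequality yield
\[ \int W \ll \frac{S}{A}+\left(\int\frac{B^2W}{w}\right)^{1/2}\left(A\int\rho W\right)^{1/2} \ll \frac{S}{A}+\left(AS\left(E+\frac{1}{\lambda_1}\right)\right)^{1/2} \, . \]
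By Proposition~\ref{foster} we have $S \ll \int W+E$. The corollary follows upon taking for $A$ a large absolute constant.
\end{proof}

\section{Main auxiliary result} \label{sec:aux}

The purpose of this section is to remove the term $1/\lambda_1$ from Corollary~\ref{withgap}.

\begin{thm} \label{gap} For sufficiently large $h$ we have $1/\lambda_1 \ll E$.
\end{thm}

Write $\lambda=\lambda_1$. We assume that $\lambda E \leq \eps$ and $1/h \leq \eps$ for some $\eps \leq 1$, and we derive a contradiction when $\eps$ is smaller than an absolute constant. The implied constants below do not depend on $\eps$.

As $E \geq \log h$, we have $\lambda \leq \lambda T_0 \ll \eps$. Corollary~\ref{withgap} gives $S \ll 1/\lambda$. In particular $1/\ell \ll 1/\lambda$ for each short geodesic. By Lemma~\ref{collarB} and Proposition~\ref{unfold} we have $m_\gamma^2/\ell \ll E$. It follows that
\begin{equation} \label{smallm} \frac{m_\gamma}{\ell} \ll \left(\frac{E}{\lambda}\right)^{1/2} \leq \frac{\sqrt{\eps}}{\lambda} \, , \qquad \lambda\sup_XB \ll \sqrt{\eps} \, . \end{equation}

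The first step is that slowly varying functions have nearly scalar Toeplitz matrices.

\begin{lem} \label{scalar} If $v$ is a smooth real function with $\DD(v) \ll \lambda$, then $\|M^0(v)\|^2 \ll \sqrt{\eps}$.
\end{lem}
\begin{proof} Write $v=v_0+v_1$, where $v_0$ is the projection of $v$ onto the eigenfunctions with $\lambda_j \leq 1/T_0$. By the Cauchy-Schwarz inequality and Proposition~\ref{unfold},
\[ \|M^0(v_0)\|^2 \leq \DD(v)\sum_{0<\lambda_j \leq 1/T_0}\frac{\|M^0(f_j)\|^2}{\lambda_j} \ll \lambda N_{T_0} \ll \eps \, . \]
By Lemmas~\ref{hankel} and~\ref{collarB}, together with (\ref{poincare}) and (\ref{smallm}),
\[ \|M^0(v_1)\|^2 \leq \int v_1^2B \ll \int v_1^2+\frac{\sqrt{\eps}}{\lambda}\DD(v_1) \ll \lambda T_0+\sqrt{\eps} \ll \sqrt{\eps} \, . \qedhere \]
\end{proof}

We apply this to the function $Y=\lambda W$. Proposition~\ref{Wbounds} gives
\begin{equation} \label{Ybounds} 0 \leq Y \ll 1 \, , \qquad \int\rho Y \ll 1 \, , \qquad \int_{\{w>A\rho\}}\rho Y \ll \frac1A \, , \qquad \DD(Y) \ll \lambda \, . \end{equation}
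By (\ref{SXi}) and (\ref{smallm}) we have $|\Delta Y| \ll 1$. The interior gradient estimate on $\dd$ then gives $|\d Y| \ll 1$.

\begin{lem} \label{Ysmall} Let $0<\zeta<1$. If $\eps$ is sufficiently small in terms of $\zeta$, then $Y \leq 3\zeta$ on $X$.
\end{lem}
\begin{proof} Suppose that $Y(x_0) \geq 2\zeta$ at a point $x_0$ outside the collars, and put $\psi=\max\{Y-\zeta,0\}$. As $Y$ is uniformly Lipschitz and $\inj(x_0) \gg 1$, we have $\int\psi \gg_\zeta 1$. By (\ref{SXi}),
\[ \int B\psi=b\int\psi+\frac12\int\pair{\d W,\d\psi} \geq b\int\psi \gg_\zeta 1 \, . \]
We have $B\psi \ll \rho Y$. By (\ref{Ybounds}) we can choose $A$, depending only on $\zeta$, such that at least half of $\int B\psi$ comes from the set $\{w \leq A\rho\}$. Since $\int\rho\psi \ll 1$, there is a point $x$ in that set with
\[ Y(x)>\zeta \, , \qquad B(x) \gg_\zeta \rho(x) \gg_\zeta w(x) \, . \]
Let $\omega$ be a holomorphic differential of norm one with $|\omega(x)|^2=B(x)$. We have $Y \geq \zeta/2$ on a disc $D(x,a) \subset \dd$ whose radius depends only on $\zeta$. The fibers of the projection of this disc to $X$ have $\ll w(x)$ points. So (\ref{meanvalue}) gives
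\[ \|M(Y)\| \geq \int Y|\omega|^2 \gg_\zeta \frac{B(x)}{w(x)} \gg_\zeta 1 \, . \]
On the other hand, Lemma~\ref{scalar} and (\ref{Ybounds}) give
\[ \|M(Y)\|^2=\|M^0(Y)\|^2+\frac1h\left(\int YB\right)^2 \ll \sqrt{\eps} \, . \]
For small $\eps$ this is a contradiction. Hence $Y<2\zeta$ outside the collars.

On a collar we have $\lambda\log(e/\ell) \ll \lambda/\sqrt{\ell} \ll \sqrt{\lambda} \ll \sqrt{\eps}$. Proposition~\ref{Wbounds}(a) and (\ref{smallm}) therefore give $Y \leq 2\zeta+O(\sqrt{\eps})$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}] Let $f=f_1$, so that $\int f^2=1$ and $\DD(f)=\lambda$. Fix $\zeta$, and let $\eps$ be as in Lemma~\ref{Ysmall}. By (\ref{SXi}) we have
\[ \int f^2B=b+\frac12\int W\Delta(f^2)=b+\int W\left(\lambda f^2-|\d f|^2\right) \geq \frac{1}{4\pi}-3\zeta \, . \]
We also have $(\int fB)^2=\frac14\lambda^2\pair{W,f}^2 \leq \frac14\lambda\DD(W) \ll 1$. With Lemma~\ref{scalar} this gives $\|M(f)\|^2 \ll \sqrt{\eps}$. Lemma~\ref{hankel}, together with (\ref{H1}) and (\ref{smallm}), now yields
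\[ \int f^2B \leq \|M(f)\|^2+\lambda\sup_X(B+H_1) \ll \sqrt{\eps}+\zeta \, . \]
These two bounds for $\int f^2B$ are incompatible if first $\zeta$ and then $\eps$ are chosen sufficiently small. This proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}} \label{sec:proofmain}

The middle inequality is part of (\ref{wilms}). The last inequality follows from Proposition~\ref{upper} and (\ref{SXi}). In view of (\ref{wilms}) and (\ref{SXi}), the first inequality follows once we show that
\begin{equation} \label{goal} S \ll \max\{\varphi(X)-h,0\}+\log h \, . \end{equation}
For large $h$, Corollary~\ref{withgap} and Theorem~\ref{gap} give $S \ll E$. After increasing the lower bound on $h$ we can absorb the term $S/h$ of $E$, and (\ref{goal}) follows.

Finitely many values of $h$ remain. Write $\mu=\max\{1,1/\mathrm{sys}(X)\}$. There are at most $3h-3$ short geodesics, so $\Lambda(X) \ll_h \mu$. By (\ref{crude}) and (\ref{rhomass}), both $\int U_{T_0}$ and $\int P_1(x,x)$ are $\ll_h \mu$. There are at most $4h-2$ eigenvalues below $1/4$ by \cite[Chapter~8]{bu}, and $1/\lambda_1 \ll_h \mu$ by \cite{swy}. Hence
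\[ \int H_{T_0} \leq \frac{4h}{\lambda_1}+4\int P_1(x,x) \ll_h \mu \, . \]
Thus $S \ll_h \mu$, and $\mu \ll_h \varphi(X)$ by (\ref{yyz}). This proves (\ref{goal}) in the remaining cases, and finishes the proof of Theorem~\ref{main}.

\section{Proofs of Theorems \ref{rigidity} and \ref{congruence} and of Corollary \ref{arithmetic}} \label{sec:corollaries}

\begin{proof}[Proof of Theorem \ref{rigidity}] The equivalence of (a), (b) and (c) is immediate from Theorem~\ref{main}. By (\ref{SXi}), assertion (c) says that $S=o(h)$.

Assume (c). By the trace formula, each primitive closed geodesic of length at most $L$ contributes $\gg_L 1$ to $\int U_1$. So the first sum in (d) is $\ll_L S$. For fixed $T \geq 1$ and large $h$ we have $H_T \leq W+\int_T^\infty p_t(0)\,\d t$. Hence
\[ \sum_{0<\lambda_j \leq 1/8}\frac{1}{\lambda_j} \leq e^{T/8}\int H_T \ll e^{T/8}S+e^{-T/8}h \, . \]
Letting first $h$ and then $T$ tend to infinity we obtain (d).

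Conversely, assume (d). Then $\Lambda(X)=o(h)$ and $\int w \ll h$. A point with $\inj(x) \leq L/2$ lies in the image of a cylinder of area $\ll_L 1$ around a primitive closed geodesic of length at most $L$. The number of such geodesics is $o(h)$. With (\ref{rhomass}) we see that the integral of $w$ over $\{\inj \leq L/2\}$ is $o(h)$ for each $L$. So (\ref{crude}) gives $\int U_T=o(h)$ for each fixed $T$. Next,
\[ \int H_T \leq \sum_{0<\lambda_j \leq 1/8}\frac{1}{\lambda_j}+8e^{-(T-1)/8}\int P_1(x,x) \leq o(h)+O(e^{-T/8}h) \, . \]
As $F \leq U_T+H_T$, we find that $\limsup c_X/h \leq 0$. Since $\Xi(X) \geq -O(\log h)$ by (\ref{SXi}), assertion (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}] In this proof all constants may depend on $O$ and $\eps$. We use the lattice point count of P.~Sarnak and X.~Xue \cite{sx}, whose proof in this case is short.

The groups $\Gamma$ in question are normal in a fixed cocompact lattice. So to bound $U_T(x)$ we may assume that $x$ lies in a fixed compact subset of $\dd$. Let $g=1+q\beta \neq 1$ have reduced norm one and satisfy $d(x,gx) \leq r$. Put $R=e^{r/2}$. The coordinates of $\beta$ are $\ll R/q$. The reduced norm $n$ of $\beta$ is a non-zero integer, and $\tr\beta=-qn$. Hence $0<|n| \ll R/q^2$.

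For given $n$, the element $2\beta-\tr\beta$ has prescribed norm in a fixed ternary lattice. Diagonalize the norm form over $\qq$, and fix one coordinate in such a way that the remaining binary form is definite. The divisor bound then shows that there are $\ll R^{1+\eps}/q$ possibilities for $\beta$. We conclude that
\[ \#\{g \neq 1 : d(x,gx) \leq r\} \ll e^{(1+\eps)r}/q^3 \, , \]
and that this set is empty unless $e^{r/2} \gg q^2$. In particular $\Lambda(X(q))=0$ for large $q$.

We have $V \ll q^3$. We also have $\lambda_1 \geq 3/16$, by Selberg's theorem and the Jacquet-Langlands correspondence. With $T=T_0+1/\lambda_1 \ll \log h$, the proof of Corollary~\ref{withgap} gives $W \leq 2U_T+O(1/h)$. Using (\ref{heat}) we obtain
\[ S \ll 1+\int_0^\infty\kappa_T(r)e^{(1+\eps)r}\,\d r \ll h^{C\eps} \]
with $C$ absolute. The theorem now follows from (\ref{wilms}) and Proposition~\ref{upper}.
\end{proof}

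\begin{proof}[Proof of Corollary \ref{arithmetic}] By a theorem of Wilms, see \cite[(1.2)]{wi2}, we have
\[ \omega_a^2 \geq \frac{h-1}{2h+1}\sum_\sigma\varphi(X_\sigma) \, . \]
By Theorem~\ref{main} and (\ref{SXi}) we have $\varphi(X_\sigma) \geq h+\frac12c_1S(X_\sigma)-O(\log h)$. Now $S(X_\sigma)>0$, the factor $(h-1)/(2h+1)$ is at least $1/5$, and $h(h-1)/(2h+1) \geq h/2-1$. A second application of (\ref{SXi}) gives the corollary.
\end{proof}

\end{document}
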